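\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[top=2cm,bottom=2cm,left=2cm,right=2cm]{geometry}
\usepackage{palatino}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{cite}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\U}{{\mathbb U}}
\newcommand{\Sph}{{\mathbf S}}
\newcommand{\dd}{{\mathfrak d}}
\newcommand{\HH}{{\mathcal H}}
\def\eps{\varepsilon}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\numberwithin{equation}{section}

\title{Small-time approximate controllability of the logarithmic Schr\"odinger equation with a single control}
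\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the logarithmic Schr\"odinger equation, the linear one included, on a closed Riemannian manifold or on $\R^d$, with one scalar bilinear control. We prove small-time global $L^2$-approximate controllability under explicit conditions on the critical points of the control potential. On every closed manifold, these conditions define an open and dense set. The control can be taken nonnegative, and it steers simultaneously any finite family of states to any family with the same Gram matrix.

The theorem of Beauchard, Carles and Pozzoli uses $2d$ controls on $\T^d$ and $d+1$ controls on $\R^d$. It rests on saturation, which is not available with one control. Here the wave function is first concentrated at the minima of the control potential. The dynamics is arbitrarily fast there, and the cubic Taylor term of the potential generates the whole unitary group.
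\end{abstract}

\section{Introduction}

\subsection{Models}

Let $\lambda\in\R$. The equations studied in this article have the form
\begin{equation}\label{eq:multi}
\Big(i\partial_t+\frac12\Delta-V\Big)\psi=\lambda\psi\log|\psi|^2+\sum_{j=1}^m u_j(t)W_j\psi,
\qquad \psi(0,\cdot)=\psi_0,
\end{equation}
on a manifold $M$ of dimension $d\ge1$. The potentials are real valued, and we work in one of two settings:
\begin{itemize}
\item $M$ is a closed connected Riemannian manifold, $V\in L^\infty(M)$ and $W_j\in C^\infty(M)$;
\item $M=\R^d$, and $V,W_1,\dots,W_m$ are \emph{at most quadratic}: they are smooth and their derivatives of order $\ge2$ are bounded.
\end{itemize}
The control is piecewise constant, $u\in PWC([0,T],\U)$, where $\U$ is $\R^m$ or $\R_+^m=[0,\infty)^m$. We write $\psi(t;u,\psi_0)$ for the solution (see Section~\ref{sec:WP}), $\|\cdot\|$ for the $L^2$-norm and $\Sph$ for the unit sphere of $L^2(M,\C)$. Our main object is the single-input equation
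\begin{equation}\label{eq:single}
\Big(i\partial_t+\frac12\Delta-V\Big)\psi=\lambda\psi\log|\psi|^2+u(t)W\psi .
\end{equation}
In the two examples below, $\sigma:=x_1+\dots+x_d$.

\paragraph{On $M=\T^d$.} One may take
\begin{equation}\label{ex:torus}
W(x)=-\sum_{j=1}^d j\cos x_j+\frac{\sin^3\sigma}{2d}.
\end{equation}
For comparison, the system treated by Beauchard, Carles and Pozzoli \cite{BCP} is \eqref{eq:multi} with the $2d$ potentials
\begin{equation}\label{BCP:torus}
\cos x_j,\ \sin x_j\quad(1\le j\le d-1),\qquad \cos\sigma,\ \sin\sigma .
\end{equation}

\paragraph{On $M=\R^d$.} One may take the Schwartz function
\begin{equation}\label{ex:Rd}
W(x)=-\exp\Big(-\sum_{j=1}^d jx_j^2-\frac{\sin^3\sigma}{2d}\Big),
\end{equation}
whereas \cite{BCP} uses the $d+1$ potentials
\begin{equation}\label{BCP:Rd}
x_1,\ \dots,\ x_d,\qquad e^{-|x|^2/2}.
\end{equation}

\subsection{Bibliographical comments}

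\subsubsection{Large time}

For linear equations with bounded control operators, exact controllability is ruled out by \cite{BMS}. Approximate controllability in large time is well understood when $\lambda=0$ and the drift has discrete spectrum. Generically, one control suffices \cite{MS}, and several states can be controlled at once \cite{BCCS}. These results use resonances between eigenvalues, and do not give small control times.

\subsubsection{Small time with several controls}

\begin{definition}
System \eqref{eq:multi} is \textbf{small-time $L^2$-approximately controllable} ($L^2$-STAC) if, given $\psi_0,\psi_1\in\Sph$ and $\eps>0$, one can find $T\le\eps$, $\theta\in\R$ and a control $u$ with $\|\psi(T;u,\psi_0)-e^{i\theta}\psi_1\|<\eps$.
\end{definition}

The first $L^2$-STAC linear Schr\"odinger equations are due to Beauchard and Pozzoli \cite{BP1}. They are posed on $\R^d$ and have two controls, one of which multiplies exactly $|x|^2$. That control produces dilations, which speed up the dynamics.

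A second method starts from the control of phases, obtained by saturation by Duca and Nersesyan \cite{DN} and by Duca and Pozzoli \cite{DP}. Combining it with transport, Beauchard and Pozzoli \cite{BP2} proved the $L^2$-STAC of the linear equation with the potentials \eqref{BCP:torus} or \eqref{BCP:Rd}. This was extended to every $\lambda\in\R$ in \cite[Theorems 1.4 and 1.5]{BCP}, the work closest to ours.

Later developments cover linear equations with a magnetic drift \cite{Poz}, on compact homogeneous spaces \cite{Par}, and on closed manifolds with potentials given by a Nash embedding (see the introduction of \cite{Ner1}). For power nonlinearities on tori, Nersesyan \cite{Ner1} proves $H^s$-approximate controllability between nowhere vanishing states with $2d+1$ controls. On the circle, exact controllability results with five controls are proved in \cite{Ner2,BDR}. All these works use at least two controls.

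\subsubsection{Small time with one control}

With one control, the results we know on the $L^2$-STAC are negative. It fails for a linear control potential on $\R^d$ \cite{BCT} (see \cite[Theorem 1.6]{BCP} for $\lambda\neq0$), and for the degenerate potentials of \cite{BBS}. A positive result holds on the circle if the Laplacian is replaced by $|\Delta|^\alpha$ with $\alpha>5/2$ \cite{BCC}.

The difficulty is a matter of sign. From a potential $W$, saturation produces the phases $e^{-it|\nabla W|^2}$ for $t\ge0$ only. A further potential is needed to undo them, so with one control the iteration never leaves the line $\R W$. To our knowledge, no single-input $L^2$-STAC equation of the form \eqref{eq:single} was known, even for $\lambda=0$ and $d=1$.

\subsection{Main results}

Let $z$ be a nondegenerate local minimum of $W$. In normal coordinates given by an orthonormal eigenbasis of the Hessian,
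\begin{equation}\label{eq:taylor}
W(\exp_z y)=W(z)+Q(y)+\Gamma(y)+O(|y|^4),\qquad Q(y)=\frac12\sum_{j=1}^d\mu_jy_j^2,
\end{equation}
where $\mu_j>0$ and $\Gamma$ is a cubic form.

\begin{definition}\label{def:adm}
A function $W\in C^\infty(M,\R)$, at most quadratic if $M=\R^d$, is \textbf{admissible} if the following conditions hold.
\begin{itemize}
\item[(A1)] $W$ has finitely many critical points, all nondegenerate, and $\{W\le c\}$ is compact for every $c<\sup W$.
\item[(A2)] If $z_1,\dots,z_\nu$ are the local minima, the $d\nu$ eigenvalues of the Hessians at these points are pairwise distinct.
\item[(A3)] At each local minimum, $\Gamma$ is invariant under no change of signs $y\mapsto(\pm y_1,\dots,\pm y_d)$ other than the identity, and $\Gamma$ is not a sum $\Gamma'(y')+\Gamma''(y'')$ for a partition of the variables into two nonempty groups.
\end{itemize}
\end{definition}

On a closed manifold, (A1) means that $W$ is a Morse function. Condition (A3) holds when no coefficient of $\Gamma$ vanishes, and for $d=1$ it reads $W'''(z)\neq0$.

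\begin{theorem}\label{thm:main}
Let $\lambda\in\R$ and let $W$ be admissible. Then equation \eqref{eq:single}, with controls $u\ge0$, has the following properties.
\begin{enumerate}
\item For all $\psi_0,\psi_1\in\Sph$, $T>0$ and $\eps>0$, there is $u\in PWC([0,T],\R_+)$ such that $\|\psi(T;u,\psi_0)-\psi_1\|<\eps$.
\item Let $a_1,\dots,a_N,b_1,\dots,b_N\in L^2(M)$. The following are equivalent:
\begin{itemize}
\item $\langle a_j,a_l\rangle=\langle b_j,b_l\rangle$ for all $j,l$;
\item for every $\eps>0$, there are $T\le\eps$ and $u\in PWC([0,T],\R_+)$ with $\max_j\|\psi(T;u,a_j)-b_j\|<\eps$.
\end{itemize}
\end{enumerate}
\end{theorem}

No global phase is needed, and the potential $W$ does not depend on $V$ or $\lambda$. The next statement shows that the minimal number of controls is one, on every closed manifold and on $\R^d$.

\begin{theorem}\label{thm:generic}
If $M$ is closed, the admissible functions form an open and dense subset of $C^\infty(M,\R)$. If $M=\R^d$, they form an open and dense subset of $|x|^2+C_b^\infty(\R^d,\R)$. The functions \eqref{ex:torus} and \eqref{ex:Rd} are admissible.
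\end{theorem}

Our method also strengthens the theorems of \cite{BCP} for their own potentials.

\begin{theorem}\label{thm:BCP}
Both conclusions of Theorem~\ref{thm:main} hold for \eqref{eq:multi}, with $\U=\R^m$, in the following cases:
\begin{enumerate}
\item $M=\T^d$, $m=2$, $W_1=-\sum_{j=1}^{d-1}j\cos x_j-\cos\sigma$ and $W_2=\cos\sigma+\sin\sigma$;
\item $M=\R^d$ with the potentials \eqref{BCP:Rd}.
\end{enumerate}
\end{theorem}

Thus two fixed combinations of the potentials \eqref{BCP:torus} suffice in every dimension. This number cannot be lowered, and (A3) cannot be replaced by a weaker condition on $\Gamma$.

\begin{theorem}\label{thm:negative}
\begin{enumerate}
\item Let $M=\T^d$, $V\in L^\infty(\T^d)$, and let $W$ be a linear combination of the functions \eqref{BCP:torus}. Then \eqref{eq:single} is not $L^2$-STAC, even with controls of both signs.
\item Let $Q$ have distinct coefficients $\mu_j>0$, and let $\Gamma$ be a cubic form violating \textup{(A3)}. There is an at most quadratic function $W$ on $\R^d$ satisfying \textup{(A1)} and \textup{(A2)}, whose only critical point is $0$ and which equals $Q+\Gamma$ near $0$, such that \eqref{eq:single} with $V=0$ is not approximately controllable, even in large time.
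\end{enumerate}
\end{theorem}

We do not obtain a necessary and sufficient condition on $W$. Neither do we treat power nonlinearities or Sobolev norms, so our results do not contain those of \cite{Ner1,Ner2,BDR}.

\subsection{Proof strategy}

We control tuples $a=(a_1,\dots,a_N)\in L^2(M)^N$. The flow, linear operators and complex conjugation act componentwise, and the norm of a tuple is the largest norm of its components. It is convenient to allow jumps along a trajectory, and to charge for them.

\begin{definition}
The \textbf{cost} $\dd(a,b)$ is the infimum of
\[
\sum_{l=1}^nT_l+\|a-a^1\|+\sum_{l=1}^{n}\|\psi(T_l;u^l,a^l)-a^{l+1}\|
\]
over all $n\ge1$, all tuples $a^1,\dots,a^{n}$ with $a^{n+1}:=b$, all $T_l\ge0$ and all $u^l\in PWC([0,T_l],\U)$. A unitary operator $L$ of $L^2(M)$ is \textbf{STAR} (small-time approximately reachable) if $\dd(a,La)=0$ for every tuple $a$.
\end{definition}

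This is stronger than the notion of $L^2$-STAR map in \cite{BP2,BCP}: one control serves all the components, and no global phase is allowed. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:cost}
\begin{enumerate}
\item One has $\dd(a,b)\le\|a-b\|$ and $\dd(a,c)\le\dd(a,b)+\dd(b,c)$. Products of STAR operators, and their unitary strong limits, are STAR.
\item One has $\dd(\overline b,\overline a)=\dd(a,b)$.
\item If $\dd(a,b)<\eps$, there are $T<\eps$ and a control $u$ such that $\|\psi(T;u,a)-b\|<\eps e^{2|\lambda|\eps}$.
\end{enumerate}
\end{lemma}

Theorems~\ref{thm:main} and~\ref{thm:BCP} both follow from one criterion.

\begin{theorem}\label{thm:criterion}
Consider system \eqref{eq:multi}. Assume that there is an admissible function $W$ such that
\begin{equation}\label{hyp:kick}
e^{-itW}\ \text{ is STAR for every }t\ge0 .
\end{equation}
Then every unitary operator of $L^2(M)$ is STAR.
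\end{theorem}

The proof has three parts.

\emph{Concentration.} Short impulses move the density by gradient descent, towards the minima of $W$. A control $c/(T-t)^2$ then shrinks the state to an arbitrarily small scale $r$. The key point is that the rescaled state stays in a compact subset of $L^2(\R^d)$ as $r\to0$.

\emph{Control near the minima.} At scale $r$, the time unit is $r^2$ and the Hamiltonian is $-\frac12\Delta+v(Q+r\Gamma)$ up to $O(r^2)$. We construct loops of the quadratic dynamics along which the cubic term adds up to a prescribed monomial. Repeating a loop $1/r$ times gives an effect of order one, in a time $O(r)$. The operators so obtained generate the unitary group of each well.

\emph{Return.} The concentration, run backwards in time, leads to the target. This gives every unitary operator that preserves the basins of the minima, hence every phase. Transport then connects the basins.

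Several ingredients are borrowed. Transport by a large phase comes from \cite{BP2} and \cite[Section 2]{BCP}, and the gain of time at small scales from \cite{BP1}. The use of a growing potential to drive a wave function to its minima is the idea of quantum Hamiltonian descent \cite{QHD}. That gradient descent avoids saddle points is proved in \cite{LSJR}. The universality of quadratic Hamiltonians together with a cubic one is a principle of Lloyd and Braunstein \cite{LB}; we prove the version that we need.

\subsection{Structure of the article}

Section~\ref{sec:WP} contains the Cauchy theory and a bound on the cost in terms of approximate solutions. Concentration is proved in Section~\ref{sec:conc}, and control near the minima in Section~\ref{sec:local}. Section~\ref{sec:global} completes the proofs of Theorems~\ref{thm:criterion} and~\ref{thm:main}. Theorems~\ref{thm:generic} and~\ref{thm:BCP} are proved in Section~\ref{sec:examples}, and Theorem~\ref{thm:negative} in Section~\ref{sec:negative}. The letter $C$ stands for constants that may vary.

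\section{Well-posedness and approximate solutions}\label{sec:WP}

\subsection{Two properties of the nonlinearity}

Let $F(w)=w\log|w|^2$. We use the inequality of Cazenave and Haraux \cite[Lemme 1.1.1]{CH},
\begin{equation}\label{eq:CH}
\big|\IM\big((\overline w-\overline{w'})(F(w)-F(w'))\big)\big|\le2|w-w'|^2,\qquad w,w'\in\C .
\end{equation}
Moreover $|F(w)|\le C(1+|w|^{1+1/d})$. Hence, by the Gagliardo--Nirenberg inequality, if $f$ is supported in a compact set $K$ and $\|f\|\le\kappa$, then
\begin{equation}\label{eq:growth}
\|Vf+\lambda F(f)\|\le C(K,\kappa)\big(1+\|f\|_{H^1}^{1/2}\big).
\end{equation}

\subsection{Well-posedness}

Let $\Sigma=H^1(M)$ if $M$ is closed, and $\Sigma=\{f\in H^1;\ |x|f\in L^2\}$ if $M=\R^d$. Let $X_T$ be the space of $\xi\in L^\infty(0,T;\Sigma)\cap C^0([0,T];L^2)$ with $\partial_t\xi\in L^\infty(0,T;\Sigma^*)$.

\begin{proposition}\label{prop:WP}
Let $u\in PWC([0,T],\U)$. For $\psi_0\in\Sigma$, equation \eqref{eq:multi} has a unique solution in $X_T$. The solution map extends by continuity to $L^2(M)$, preserves the norm, and satisfies
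\begin{equation}\label{eq:lip}
\|\psi(t;u,\psi_0)-\psi(t;u,\psi_0')\|\le e^{2|\lambda|t}\|\psi_0-\psi_0'\| .
\end{equation}
If $\xi\in X_T$ and $e:=(i\partial_t+\frac12\Delta-V-\sum u_jW_j)\xi-\lambda F(\xi)$ belongs to $L^1(0,T;L^2)$, then
\begin{equation}\label{eq:stab}
\|\psi(T;u,\psi_0)-\xi(T)\|\le e^{2|\lambda|T}\Big(\|\psi_0-\xi(0)\|+\int_0^T\|e(t)\|\,dt\Big).
\end{equation}
\end{proposition}

\begin{proof}
For existence we may take $u$ constant and $\psi_0\in\Sigma$. On $\R^d$ the total potential is at most quadratic, and existence is \cite[Proposition 1.3]{CF}; see also \cite[Proposition 2.2]{BCP}.

On a closed manifold, truncate $\log|w|^2$ at the levels $\pm n$. The nonlinearity becomes globally Lipschitz, so there is a global $H^1$ solution $\psi_n$ with conserved mass and energy \cite[Theorem 3.3.1]{Caz}. The potential and nonlinear parts of the energy are bounded by $C(1+\int|\psi_n|^{2+2/d})\le C(1+\|\psi_n\|_{H^1})$, uniformly in $n$. So $\psi_n$ is bounded in $L^\infty H^1$ and $\partial_t\psi_n$ in $L^\infty H^{-1}$. A subsequence converges in $C^0([0,T];L^q)$ for $q=2$ and for some $q>2$, and the limit solves \eqref{eq:multi}.

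For $w=\psi-\xi$, inequality \eqref{eq:CH} gives $\frac{d}{dt}\|w\|^2\le4|\lambda|\|w\|^2+2\|e\|\|w\|$. This proves \eqref{eq:stab}, uniqueness and \eqref{eq:lip} for data in $\Sigma$. The rest follows by density.
\end{proof}

\subsection{The cost of an approximate solution}

A \emph{test curve} is a continuous map $\xi:[0,T]\to H^2(M)^N$, with $T\le1$, which is piecewise $C^1$ with values in $L^2(M)^N$ and has its supports in a fixed compact set $K$.

\begin{lemma}\label{lem:approx}
Let $\xi$ be a test curve with $\|\xi(t)\|\le\kappa$. The estimate
\begin{equation}\label{eq:approx}
\dd(\xi(0),\xi(T))\le C(K,\kappa)\int_0^T\Big(1+\|\xi\|_{H^1}^{1/2}+\big\|(i\partial_t+\tfrac12\Delta-\mathcal V(t))\xi\big\|\Big)dt
\end{equation}
holds in the following cases:
\begin{enumerate}
\item $\mathcal V=\sum u_j(t)W_j$ with $u\in PWC([0,T],\U)$, in particular $\mathcal V=0$;
\item $\mathcal V=u(t)W$, where $W$ satisfies \eqref{hyp:kick} and $u:[0,T]\to\R_+$ is bounded and piecewise continuous.
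\end{enumerate}
\end{lemma}

\begin{proof}
The first case follows from \eqref{eq:stab} and \eqref{eq:growth}. For the second one, cut $[0,T]$ into intervals $[t_l,t_{l+1}]$ of length at most $h$. On each of them, let $\eta(t)=e^{i\theta(t)W}\xi(t)$ with $\theta(t)=\int_{t_l}^tu$. As $h\to0$, uniformly in $t$,
\[
(i\partial_t+\tfrac12\Delta)\eta=e^{i\theta W}(i\partial_t+\tfrac12\Delta-uW)\xi+O_{L^2}(h),\qquad
\|\eta\|_{H^1}\le\|\xi\|_{H^1}+O(h).
\]
The first case, with $\mathcal V=0$, bounds $\dd(\xi(t_l),\eta(t_{l+1}))$. By \eqref{hyp:kick}, $\dd(\eta(t_{l+1}),\xi(t_{l+1}))=0$. We sum over $l$ and let $h\to0$.
\end{proof}

\begin{lemma}\label{lem:kick}
For every $\alpha\in\U$, the operator $e^{-i\sum\alpha_jW_j}$ is STAR.
\end{lemma}

\begin{proof}
As in \cite[Proposition 3.2]{BCP}, take $a\in C_c^\infty(M)^N$, $u=\alpha/\tau$ and $\xi(t)=e^{-i\frac t\tau\sum\alpha_jW_j}a$ on $[0,\tau]$. The right-hand side of \eqref{eq:approx} is $O(\tau)$. We conclude by density.
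\end{proof}

\section{Concentration at the minima}\label{sec:conc}

From here to the end of the proof of Theorem~\ref{thm:criterion}, $W$ is admissible and satisfies \eqref{hyp:kick}.

\subsection{Transport and gradient descent}

For a diffeomorphism $\Phi$ of $M$ with Jacobian $|D\Phi|$, let $\Phi_*f=(|D\Phi|^{-1/2}f)\circ\Phi^{-1}$. This operator is unitary. If $\varphi\in C^\infty(M,\R)$ has a bounded Hessian, there is $h_0>0$ such that
\[
\Phi_h^\varphi(x):=\exp_x(h\nabla\varphi(x))
\]
is a diffeomorphism for $|h|\le h_0$.

\begin{lemma}\label{lem:WKB}
For $|h|\le h_0$, there is $\vartheta\in C^\infty(M,\R)$ such that, for every $a\in C_c^\infty(M)^N$,
\[
\dd\big(e^{ih\varphi/\tau}a,\ e^{i\vartheta/\tau}(\Phi_h^\varphi)_*a\big)\underset{\tau\to0}{\longrightarrow}0 .
\]
\end{lemma}

\begin{proof}
For $s\in[0,1]$, define $\phi$ by $\phi(s,\Phi_{sh}^\varphi(x))=h\varphi(x)+\frac s2h^2|\nabla\varphi(x)|^2$, and let $a(s)=(\Phi_{sh}^\varphi)_*a$. By the method of characteristics,
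\[
\partial_s\phi+\tfrac12|\nabla\phi|^2=0,\qquad\partial_sa+\langle\nabla\phi,\nabla a\rangle+\tfrac12a\Delta\phi=0 .
\]
Thus $\xi(t)=e^{i\phi(t/\tau)/\tau}a(t/\tau)$ satisfies $(i\partial_t+\frac12\Delta)\xi=\frac12e^{i\phi/\tau}\Delta a$, and $\|\xi\|_{H^1}=O(1/\tau)$. By \eqref{eq:approx}, $\dd(\xi(0),\xi(\tau))=O(\tau^{1/2})$. We take $\vartheta=\phi(1)$.
\end{proof}

We fix $h>0$ so small that Lemma~\ref{lem:WKB} applies to $\varphi=-W$ and $h\|\nabla^2W\|_{L^\infty}<1$. Let $\Phi=\Phi_h^{-W}$, and let $\Omega_k$ be the set of points $x$ such that $\Phi^n(x)\to z_k$.

\begin{lemma}\label{lem:basins}
The sets $\Omega_1,\dots,\Omega_\nu$ are open and disjoint, and their union has full measure. Moreover $\Phi^n\to z_k$ uniformly on the compact subsets of $\Omega_k$.
\end{lemma}

\begin{proof}
Taylor's formula gives $W(\Phi(x))\le W(x)-\frac h2|\nabla W(x)|^2$. By (A1), every orbit is relatively compact, and $\nabla W$ tends to zero along it. The steps tend to zero and the critical points are finite in number, so the orbit converges to a critical point.

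At a critical point, $D\Phi=I-h\nabla^2W$ is hyperbolic. A local minimum is an attracting fixed point, which gives the openness and the uniform convergence. At any other critical point, $D\Phi$ has an eigenvalue larger than $1$. The stable manifold then has dimension less than $d$, so it is negligible.
\end{proof}

\begin{proposition}\label{prop:descent}
Let $a\in C_c^\infty(M)^N$, $n\in\N$ and $\eps>0$. There is $\vartheta\in C^\infty(M,\R)$ such that $\dd(a,e^{i\vartheta}\Phi_*^na)<\eps$.
\end{proposition}

\begin{proof}
For $n=1$, apply the STAR operator $e^{-ihW/\tau}$, and then Lemma~\ref{lem:WKB} with $\tau$ small. The resulting tuple is again in $C_c^\infty(M)^N$, and $\Phi_*e^{i\vartheta}=e^{i\vartheta\circ\Phi^{-1}}\Phi_*$. We conclude by induction.
\end{proof}

\subsection{Rescaling near the minima}

Let $\HH=L^2(\R^d)^\nu$, with its Hilbert norm; the $k$-th component is attached to $z_k$. Let $p=-i\nabla_y$, and let $\Sigma^\ell$ be the space of $f\in\HH$ such that $y^\alpha\partial^\beta f\in\HH$ for $|\alpha|+|\beta|\le\ell$. On $\HH$ we consider
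\[
P=\tfrac12|p|^2,\qquad D=\tfrac12(y\cdot p+p\cdot y),\qquad Z(\theta)=\bigoplus_ke^{-i\theta W(z_k)},
\]
and the multiplications $Q=\bigoplus Q_k$ and $\Gamma=\bigoplus\Gamma_k$ by the polynomials of \eqref{eq:taylor}.

Let $g_k$ be the metric in the normal coordinates at $z_k$. The map $\iota_kf=((\det g_k)^{-1/4}f)\circ\exp_{z_k}^{-1}$ is an $L^2$-isometry on functions supported near $0$. It satisfies $\iota_k^{-1}\Delta\iota_k=\dv(g_k^{-1}\nabla\cdot)+q_k$, with $q_k$ smooth.

Fix a radial function $\chi\in C_c^\infty(B(0,1),[0,1])$ equal to $1$ on $B(0,1/2)$. Let $\delta\in(0,1]$ be so small that the balls $B(z_k,2\delta)$ are disjoint normal balls. We set
\[
G_k(x)=\chi\big(\tfrac x{2\delta}\big)\big(g_k^{-1}(x)-I\big),\qquad
R_k(x)=\chi\big(\tfrac x{2\delta}\big)\big(W(\exp_{z_k}x)-W(z_k)-Q_k(x)\big).
\]
These functions are supported in $B(0,2\delta)$. With $C$ independent of $\delta$,
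\begin{equation}\label{eq:GR}
|G_k|+|x||\nabla G_k|+|x|^2|\nabla^2G_k|\le C|x|^2,\qquad|R_k|+|x||\nabla R_k|\le C|x|^3 .
\end{equation}
For $r\in(0,1]$ and $v\ge0$, define
\[
B_r(v)=\bigoplus_k\Big(-\tfrac12\dv\big(G_k(ry)\nabla\cdot\big)+\frac v{r^2}R_k(ry)\Big),\qquad
J_rf=\sum_k\iota_k\Big(\chi\big(\tfrac x\delta\big)r^{-d/2}f_k\big(\tfrac xr\big)\Big).
\]
The map $J_r:\HH\to L^2(M)$ is a linear contraction which commutes with complex conjugation.

\begin{lemma}\label{lem:rescale}
Let $r(t)\in(0,1]$ be smooth and let $u\ge0$ be bounded and piecewise continuous. Set $s(t)=\int_0^tr^{-2}$, $\theta(t)=\int_0^tu$ and $v=r^4u$. Let $\xi$ be continuous in $\Sigma^2$ and piecewise $C^1$ in $\HH$, and let $\Xi(t)=J_{r(t)}Z(\theta(t))\xi(s(t))$. Then $\|\Xi\|_{H^1}\le C(\|\xi\|+r^{-1}\|\nabla\xi\|)$, and
\begin{align*}
\big\|(i\partial_t+\tfrac12\Delta-uW)\Xi\big\|\le{}&r^{-2}\big\|\big(i\partial_s-P-vQ-B_r(v)+r\dot rD\big)\xi\big\|\\
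&+C\big(\|\xi\|+r^{-1}\|\nabla\xi\|_{L^2(|y|\ge\delta/2r)}\big),
\end{align*}
where $C$ depends only on $M$, $W$ and $\delta$.
\end{lemma}

\begin{proof}
The first bound is clear. The factor $Z(\theta)$ absorbs the constants $uW(z_k)$. Let $f=r^{-d/2}\xi_k(s,x/r)$. By the chain rule, $\big(i\partial_t+\frac12\dv((I+G_k)\nabla\cdot)-u(Q_k+R_k)\big)f$ is the $k$-th component of
\[
r^{-2}r^{-d/2}\big[(i\partial_s-P-vQ-B_r(v)+r\dot rD)\xi\big](s,x/r).
\]
On the support of $\chi(\cdot/\delta)$, we have $I+G_k=g_k^{-1}$ and $Q_k+R_k=W\circ\exp_{z_k}-W(z_k)$. The remaining terms are $\frac12q_k\chi(\cdot/\delta)f$ and $\frac12[\dv(g_k^{-1}\nabla\cdot),\chi(\cdot/\delta)]f$. The commutator has order one and is supported in $\delta/2\le|x|\le\delta$.
\end{proof}

\subsection{A key ingredient}

We fix $c>0$ such that $c\mu>1/4$ for all the eigenvalues $\mu$ of (A2). The control $u=c/(r_0^2-t)^2$ corresponds to $r^2=r_0^2-t$, that is, to
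\[
r=r_0e^{-s/2},\qquad v=c,\qquad r\dot r=-\tfrac12 .
\]
We are therefore led to the linear equation
\begin{equation}\label{eq:model}
i\partial_s\xi=H(s)\xi,\qquad H(s)=H_0+B(s),\qquad H_0=P+cQ+\tfrac12D,\qquad B(s)=B_{r_0e^{-s/2}}(c).
\end{equation}

\begin{lemma}\label{lem:model}
If $\delta$ is small enough, then for every $r_0\in(0,1]$ equation \eqref{eq:model} has a unitary propagator, which acts componentwise. For $\xi(0)\in\Sigma^2$, the solution belongs to $C^0(\R_+;\Sigma^2)\cap C^1(\R_+;\HH)$ and satisfies
\begin{equation}\label{eq:bounds}
\|\xi(s)\|_{\Sigma^1}\le Ce^{s/18}\|\xi(0)\|_{\Sigma^1},\qquad\sup_{s\ge0}\|\xi(s)\|_{\Sigma^1}<\infty,
\end{equation}
with $C$ independent of $r_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: The perturbation is small.} On each component,
\[
H_0=\tfrac12\big|p+\tfrac y2\big|^2+\tfrac12\sum_j\big(c\mu_j-\tfrac14\big)y_j^2,
\]
which is conjugate to a harmonic oscillator by $e^{i|y|^2/4}$. So $H_0$ is self-adjoint on $\Sigma^2$, with $\|H_0f\|\asymp\|f\|_{\Sigma^2}$ and $\langle H_0f,f\rangle\asymp\|f\|_{\Sigma^1}^2$.

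The derivative $B'(s)$ has the same form as $B(s)$, with $G_k$ and $R_k$ replaced by $-\frac12x\cdot\nabla G_k$ and $R_k-\frac12x\cdot\nabla R_k$. By \eqref{eq:GR}, and since $|ry|\le2\delta$ on the supports, both $X=B(s)$ and $X=B'(s)$ satisfy
\begin{equation}\label{eq:X}
\|Xf\|\le C\delta\|f\|_{\Sigma^2},\qquad|\langle Xf,f\rangle|\le C\delta\|f\|_{\Sigma^1}^2,\qquad
|\langle Xf,f\rangle|\le Cr\|f\|_{\Sigma^1}\|f\|_{\Sigma^2}.
\end{equation}
For the last bound, we used that the coefficient of the second order part is $O(r|y|)$ and that the potential part is $O(r|y|^3)$. We fix $\delta$ so that $\|Xf\|\le\frac1{10}\|H_0f\|$ and $|\langle Xf,f\rangle|\le\frac1{10}\langle H_0f,f\rangle$. Then $H(s)$ is self-adjoint on $\Sigma^2$, its graph and form norms are uniformly equivalent to those of $H_0$, and
\begin{equation}\label{eq:ninth}
\|B'f\|\le\tfrac19\|Hf\|,\qquad|\langle B'f,f\rangle|\le\tfrac19\langle Hf,f\rangle .
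\end{equation}
The domain is constant and $s\mapsto H(s)f$ is $C^1$ for $f\in\Sigma^2$. Kato's theorem \cite[Theorem X.70]{RS2} gives the propagator and the stated regularity.

\step{Step 2: Estimates with a small loss.} For two solutions $\xi,\eta$ with data in $\Sigma^2$, we have $\frac d{ds}\langle H\xi,\eta\rangle=\langle B'\xi,\eta\rangle$. Taking $\eta=\xi$, the energy $E=\langle H\xi,\xi\rangle$ satisfies $|E'|\le E/9$ by \eqref{eq:ninth}. This proves the first bound in \eqref{eq:bounds}. Taking the supremum over $\eta$ of norm one, we get
\[
\|H(s)\xi(s)\|\le\|H(0)\xi(0)\|+\frac19\int_0^s\|H\xi\| .
\]
Hence $\|\xi(s)\|_{\Sigma^2}\le Ce^{s/9}\|\xi(0)\|_{\Sigma^2}$.

\step{Step 3: We remove the loss.} By Step 2 and the last bound in \eqref{eq:X},
\[
|E'(s)|\le Ce^{-s/2}e^{s/18}e^{s/9}\|\xi(0)\|_{\Sigma^2}^2=Ce^{-s/3}\|\xi(0)\|_{\Sigma^2}^2 .
\]
So $E$ is bounded.
\end{proof}

The value of $\delta$ is now fixed.

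\begin{proposition}\label{prop:conc}
Let $a\in L^2(M)^N$ and $\eps>0$. Let $E_k$ be the span of the functions $\mathbf 1_{\Omega_k}a_j$. There are linear isometries $\Lambda_k:E_k\to L^2(\R^d)$ and a sequence $r_n\to0$ such that, with $\Lambda=\bigoplus\Lambda_k$,
\[
\dd(a,J_{r_n}\Lambda a)\le\eps\qquad\text{for every }n .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Descent.} By approximating an orthonormal basis, we find linear isometries $E_k\to C_c^\infty(\Omega_k)$ arbitrarily close to the inclusion. We may thus assume $E_k\subset C_c^\infty(\Omega_k)$. Let $\rho\in(0,\delta/2)$. By Lemma~\ref{lem:basins} and Proposition~\ref{prop:descent}, there is an operator $L=e^{i\vartheta}\Phi_*^l$ which maps each $E_k$ into $C_c^\infty(B(z_k,\rho))$, and such that $b:=La$ satisfies $\dd(a,b)<\eps/3$.

\step{Step 2: Shrinking.} Let $r_0\in(0,1]$. For $f\in\bigoplus E_k$, let $\xi^f$ be the solution of \eqref{eq:model} with data
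\[
\xi_k^f(0,y)=r_0^{d/2}\big(\iota_k^{-1}L\mathbf 1_{\Omega_k}f\big)(r_0y).
\]
Let $\xi=(\xi^{a_j})_j$, and let $\Xi$ be given by Lemma~\ref{lem:rescale}, with $r^2=r_0^2-t$ and $u=c/r^4$. Then $\Xi(0)=b$. For every $t<r_0^2$, Lemmas~\ref{lem:approx}, \ref{lem:rescale} and~\ref{lem:model}, together with $dt=r^2ds$, give
\begin{align*}
\dd(b,\Xi(t))&\le C\int_0^t\big(1+r^{-1}\|\nabla\xi\|\big)\,dt'
\le Cr_0^2+Cr_0\|\xi(0)\|_{\Sigma^1}\int_0^\infty e^{-s/2+s/18}ds\\
&\le C\big(r_0+\rho+r_0^2\|b\|_{H^1}\big).
\end{align*}
The last line uses $|y|\le\rho/r_0$ on the support of $\xi(0)$. The constant $C$ depends on $\|a\|$, but not on $\rho$, $L$, $r_0$ or $t$. We choose $\rho$ with $C\rho<\eps/6$, which determines $b$. We then choose $r_0$ so small that $\dd(b,\Xi(t))<\eps/3$ for all $t<r_0^2$.

\step{Step 3: Compactness.} Let $t_n\uparrow r_0^2$ and $r_n=r(t_n)$. The maps $\Lambda^{(n)}:f\mapsto Z(\theta(t_n))\xi^f(s(t_n))$ are linear isometries on the finite-dimensional space $\bigoplus E_k$, and they send $E_k$ to the $k$-th component. By \eqref{eq:bounds} they are bounded with values in $\Sigma^1$, which is compactly embedded in $\HH$. So a subsequence converges to an isometry $\Lambda=\bigoplus\Lambda_k$. Since $\Xi(t_n)=J_{r_n}\Lambda^{(n)}a$, the conclusion holds along this subsequence for $n$ large.
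\end{proof}

\section{Control near the minima}\label{sec:local}

Let $\mathcal G$ be the set of unitary operators $U=\bigoplus U_k$ of $\HH$ such that
\begin{equation}\label{eq:G}
\dd(J_rf,J_rUf)\underset{r\to0}{\longrightarrow}0\qquad\text{for every tuple }f\in\HH^N .
\end{equation}
By Lemma~\ref{lem:cost}, $\mathcal G$ is a semigroup, it is strongly closed among unitary operators, and it is enough to check \eqref{eq:G} for Schwartz functions. This section is devoted to the following result.

\begin{theorem}\label{thm:local}
The set $\mathcal G$ contains $\bigoplus U_k$ for all unitary operators $U_1,\dots,U_\nu$ of $L^2(\R^d)$.
\end{theorem}

\subsection{A control system on a Lie group}

We list the variables of all the wells as $(y_j,p_j)_{1\le j\le d\nu}$, and we view
\[
P=\tfrac12\sum p_j^2,\qquad Q=\tfrac12\sum\mu_jy_j^2,\qquad\Gamma=\sum_k\Gamma_k
\]
as polynomials on $\R^{2d\nu}$. Let $\mathfrak s$ be the span of the $y_j^2$, $y_jp_j$, $p_j^2$. With the Poisson bracket $\{f,f'\}=\partial_yf\cdot\partial_pf'-\partial_pf\cdot\partial_yf'$, it is the Lie algebra of $\mathbb S=SL_2(\R)^{d\nu}$. Let $\mathcal C$ be the space of sums $\sum_kA_k$, where $A_k$ is a real cubic form in the $2d$ variables of the $k$-th well.

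For $v\in PWC([0,S],\R_+)$, let $\gamma_v(s)\in\mathbb S$ be the Hamiltonian flow of $P+v(s)Q$, and let
\[
A_v(s)=\int_0^sv(s')\,\Gamma\circ\gamma_v(s')\,ds'\in\mathcal C .
\]

\begin{proposition}\label{prop:Lie}
\begin{enumerate}
\item Every element of $\mathbb S$ equals $\gamma_v(S)$ for some $S$ and $v$.
\item If the monomial $y^\alpha$ appears in $\Gamma$ and $t\in\R$, there are $S$ and $v$ such that $\gamma_v(S)=I$ and $A_v(S)=ty^\alpha$.
\end{enumerate}
\end{proposition}

\begin{proof}
Concatenation of controls corresponds to the product
\[
(\gamma',A')(\gamma,A)=(\gamma'\gamma,A+A'\circ\gamma),
\]
which makes $\mathbb S\times\mathcal C$ a Lie group. Its Lie algebra is $\mathfrak s\oplus\mathcal C$, with the Poisson bracket except that $[\mathcal C,\mathcal C]=0$. The pairs $(\gamma_v(S),A_v(S))$ form the semigroup $\mathcal A$ generated by the elements $\exp(s(P+v(Q+\Gamma)))$, $s,v\ge0$. Let $\mathfrak g$ be the Lie algebra generated by $P$ and $Q+\Gamma$, and let $\mathbb G$ be the corresponding connected Lie subgroup, with its own topology.

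\step{Step 1: We prove that $\mathfrak g$ projects onto $\mathfrak s$ and contains $y^\alpha$.} The projection contains $P$, $Q$ and $\{Q,P\}=\sum\mu_jy_jp_j$. The bracket with the last element multiplies $p_j^2$ by $2\mu_j$ and $y_j^2$ by $-2\mu_j$. The $\mu_j$ are distinct by (A2), so the projection contains each $p_j^2$ and each $y_j^2$. It is therefore $\mathfrak s$.

It follows that $\mathfrak g\cap\mathcal C$ is stable under brackets with $\mathfrak s$. It contains $\mathrm{ad}_P^3(Q+\Gamma)=-6\Gamma(p)$. Since $\{y_jp_j,p^\alpha\}=\alpha_jp^\alpha$, it contains each monomial $p^\alpha$ of $\Gamma(p)$. Since $\{y_j^2,\cdot\}=2y_j\partial_{p_j}$, it contains $y^\alpha$.

\step{Step 2: We prove that $\mathcal A=\mathbb G$.} The projection $\pi:\mathbb G\to\mathbb S$ is a surjective homomorphism, hence an open map. For $v>0$, the flow of $P+vQ$ lies in a torus. The closure of $\pi(\mathcal A)$ thus contains this flow for negative times as well. These flows generate $\mathbb S$ by Step 1, so $\pi(\mathcal A)$ is dense.

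By the accessibility theorem for bracket generating systems \cite{JS}, the interior $\mathcal A^\circ$ of $\mathcal A$ in $\mathbb G$ is not empty. The open set $-\pi(\mathcal A^\circ)^{-1}$ meets $\pi(\mathcal A)$, and $\mathcal A\mathcal A^\circ\subset\mathcal A^\circ$. So $\mathcal A^\circ$ contains an element $(-I,A)$. Cubic forms are odd, hence
\[
(-I,A)^2=(I,A+A\circ(-I))=(I,0).
\]
The semigroup $\mathcal A$ therefore contains a neighbourhood of the identity. As $\mathbb G$ is connected, $\mathcal A=\mathbb G$. Both statements follow, because $(I,ty^\alpha)=\exp(ty^\alpha)$.
\end{proof}

\subsection{Quadratic and cubic operators}

For $A=\sum A_k$ in $\mathfrak s$ or $\mathcal C$, let $\Op(A)$ be the direct sum of the Weyl quantizations of the $A_k$. Let $U_v(s)$ be the propagator of $P+v(s)Q$ on $\HH$. We use three facts on the metaplectic representation \cite[Chapter 4]{Fol}:
\begin{itemize}
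\item $U_v(s)$ is bounded on the Schwartz space, uniformly for $s\in[0,S]$;
\item $U_v(s)^{-1}\Op(A)U_v(s)=\Op(A\circ\gamma_v(s))$;
\item two products of operators $e^{-i\Op(q)}$, $q\in\mathfrak s$, with the same classical flow agree up to a sign in each component.
\end{itemize}

\begin{lemma}\label{lem:loop}
Let $v\in PWC([0,S],\R_+)$ and $\theta_r=r^{-2}\int_0^Sv$. For $r$ small, uniformly for $f$ in a bounded set of Schwartz tuples,
\[
\dd\Big(J_rf,\ J_rZ(\theta_r)U_v(S)\big(f-ir\Op(A_v(S))f\big)\Big)\le Cr^{3/2}.
\]
\end{lemma}

\begin{proof}
Let $\xi(s)=U_v(s)\big(f-ir\Op(A_v(s))f\big)$. It is bounded in the Schwartz space, and
\[
(i\partial_s-P-vQ)\xi=rv\Gamma U_v(s)f=rv\Gamma\xi+O_{L^2}(r^2).
\]
By \eqref{eq:GR} and the bound $|R_k-\Gamma_k|\le C|x|^4$ on $\R^d$, we also have $B_r(v)\xi=rv\Gamma\xi+O_{L^2}(r^2)$. We apply Lemma~\ref{lem:rescale} with $r$ constant and $u(t)=r^{-4}v(t/r^2)$. Since $r^{-1}\|\nabla\xi\|_{L^2(|y|\ge\delta/2r)}\le C\||y|\nabla\xi\|$, we get
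\[
\|(i\partial_t+\tfrac12\Delta-uW)\Xi\|\le C,\qquad\|\Xi\|_{H^1}\le C/r .
\]
The duration is $r^2S$, so \eqref{eq:approx} gives the result.
\end{proof}

The constant phases $Z(\theta)$ can be removed at no cost.

\begin{lemma}\label{lem:Z}
For $f\in\HH^N$, one has $\sup_{\theta\in\R}\dd(J_rZ(\theta)f,J_rf)\to0$ as $r\to0$.
\end{lemma}

\begin{proof}
The closure of $Z(\R_+)$ is a compact group. Given $\eta>0$, there is therefore $\ell>0$ such that each $\theta\in\R$ has a $\theta'\in[0,\ell]$ with $\|Z(\theta+\theta')-I\|\le\eta$. By dominated convergence,
\[
\|e^{-i\theta'W}J_rZ(\theta)f-J_rZ(\theta+\theta')f\|\underset{r\to0}{\longrightarrow}0,
\]
uniformly in $\theta\in\R$ and $\theta'\in[0,\ell]$. As $e^{-i\theta'W}$ is STAR, the supremum is at most $\eta\|f\|+o(1)$.
\end{proof}

\begin{proposition}\label{prop:gates}
The set $\mathcal G$ contains $e^{-i\Op(q)}$ for every $q\in\mathfrak s$. It contains $e^{-i\Op(ty^\alpha)}$ for every $t\in\R$ and every monomial $y^\alpha$ of $\Gamma$.
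\end{proposition}

\begin{proof}
\emph{Step 1: Quadratic operators.} By Lemmas~\ref{lem:loop} and~\ref{lem:Z}, $U_v(S)\in\mathcal G$ for every $v$. Choose $v$ such that $\gamma_v(S)$ is the flow of $q$ at time $1/2$. Then $U_v(S)^2=e^{-i\Op(q)}$.

\step{Step 2: Cubic operators.} Let $A=\Op(ty^\alpha)$. Take the control given by Proposition~\ref{prop:Lie} for $t/2$, and run it twice. We obtain $v$ with $U_v(S)=I$ and $\Op(A_v(S))=A$. Let $f$ be a Schwartz tuple and $n=\lfloor1/r\rfloor$. The tuples
\[
f^l=Z(l\theta_r)e^{-ilrA}f,\qquad0\le l\le n,
\]
are bounded in the Schwartz space, uniformly in $r$. Since $e^{-irA}f^l=f^l-irAf^l+O_{L^2}(r^2)$, Lemma~\ref{lem:loop} gives $\dd(J_rf^l,J_rf^{l+1})\le Cr^{3/2}$. Summing over $l$,
\[
\dd\big(J_rf,J_rZ(n\theta_r)e^{-inrA}f\big)\le Cr^{1/2}.
\]
We conclude with Lemma~\ref{lem:Z}, since $nr\to1$.
\end{proof}

\subsection{Generation of the unitary group}

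\begin{proof}[Proof of Theorem~\ref{thm:local}]
We fix a well $k$ and call its variables $y_1,\dots,y_d$. Let $\mathcal G_k$ be the set of unitary operators $U$ of $L^2(\R^d)$ such that $U$ and $U^{-1}$, extended by the identity on the other components, belong to $\mathcal G$. It is a strongly closed group, and we must show that it contains every unitary operator.

Let $\mathcal P$ be the vector space of real polynomials $\varphi(y)$ such that $e^{it\varphi}\in\mathcal G_k$ for all $t\in\R$. Let $\mathcal I$ be the set of exponents of the monomials of $\Gamma_k$. By Proposition~\ref{prop:gates}, $\mathcal P$ contains the $y_j^2$ and the $y^\alpha$, $\alpha\in\mathcal I$.

\step{Step 1: We prove that $\partial_j\varphi\,\partial_j\varphi'\in\mathcal P$ whenever $\varphi,\varphi'\in\mathcal P$.} For $\tau>0$, the group $\mathcal G_k$ contains
\[
e^{-i\varphi/\tau}e^{-it\tau^2p_j^2}e^{i\varphi/\tau}=\exp\big(-it(\tau p_j+\partial_j\varphi)^2\big).
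\]
On a Schwartz function, Duhamel's formula shows that this differs from $e^{-it(\partial_j\varphi)^2}$ by $O(\tau)$. Hence $(\partial_j\varphi)^2\in\mathcal P$, and we polarize. For monomials, this reads
\begin{equation}\label{eq:rule}
y^\alpha,\,y^\beta\in\mathcal P,\quad\alpha_j\ge1,\quad\beta_j\ge1\qquad\Longrightarrow\qquad y^{\alpha+\beta-2e_j}\in\mathcal P .
\end{equation}

\step{Step 2: We find a monomial $y^\beta$ such that $y^\beta\mathcal R\subset\mathcal P$, where $\mathcal R$ is the unital algebra generated by the $y_j^2$ and the $y^\alpha$, $\alpha\in\mathcal I$.} If $d=1$, then $y^3\in\mathcal P$ by (A3), and \eqref{eq:rule} gives $y^2\R[y]\subset\mathcal P$.

Let $d\ge2$. We call two distinct indices $j,l$ adjacent if some $\alpha\in\mathcal I$ has the form $e_j+e_l+e_n$, where $n$ may equal $j$ or $l$. By (A3), this graph is connected. For such an $\alpha$, rule \eqref{eq:rule} with the index $n$ gives $y^{2\alpha-2e_n}=y_j^2y_l^2\in\mathcal P$. Using \eqref{eq:rule} again, a monomial of $\mathcal P$ that contains $y_l$ remains in $\mathcal P$ after multiplication by $y_j^2$.

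Starting from $y_1^2$, we thus obtain $y^\beta\in\mathcal P$ containing every variable. Any such monomial remains in $\mathcal P$ after multiplication by any $y_j^2$. It also does after multiplication by $y^\alpha$, $\alpha\in\mathcal I$: choose $j$ with $\alpha_j\ge1$, multiply by $y_j^2$, and apply \eqref{eq:rule}.

\step{Step 3: We prove that $e^{i\varphi}\in\mathcal G_k$ for every continuous real function $\varphi$.} The algebra $\mathcal R$ separates the points of $(\R\setminus\{0\})^d$. Indeed, two points that it does not separate differ by a change of signs which fixes every $y^\alpha$, $\alpha\in\mathcal I$; by (A3) this change is the identity. By the Stone--Weierstrass theorem, applied to $\varphi/y^\beta$, there is $\varphi_n\in y^\beta\mathcal R$ with $|\varphi_n-\varphi|\le1/n$ on $\{1/n\le|y_j|\le n\text{ for all }j\}$. Then $\varphi_n\to\varphi$ almost everywhere, so $e^{i\varphi_n}\to e^{i\varphi}$ strongly.

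\step{Step 4: Conclusion.} Let $\mathfrak a$ be the set of bounded self-adjoint operators $A$ such that $e^{itA}\in\mathcal G_k$ for all $t\in\R$. It is a real vector space by the Trotter formula. It is stable under bounded strong limits and under conjugation by $\mathcal G_k$. By Step 3, it contains $\cos(\zeta\cdot y+\theta)$ for all $\zeta\in\R^d$ and $\theta\in\R$. Conjugating by the rotations $e^{-it_j(p_j^2+y_j^2)}\in\mathcal G_k$, we find that it contains $\cos(\zeta\cdot y+\zeta'\cdot p+\theta)$ for all $\zeta,\zeta',\theta$.

So $\mathfrak a$ contains the self-adjoint part of the span of the Weyl operators $e^{i(\zeta\cdot y+\zeta'\cdot p)}$. This span is an irreducible unital $*$-algebra. By the bicommutant theorem and Kaplansky's density theorem, every bounded self-adjoint operator is a bounded strong limit of self-adjoint elements of it, and hence belongs to $\mathfrak a$. Finally, every unitary operator has the form $e^{iA}$ with $A$ bounded and self-adjoint.
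\end{proof}

\section{Control of phases and of all unitary operators}\label{sec:global}

\subsection{Operators that preserve the basins}

\begin{proposition}\label{prop:blocks}
Every unitary operator $L$ of $L^2(M)$ that preserves each $L^2(\Omega_k)$ is STAR. In particular, $e^{i\varphi}$ is STAR for every measurable real function $\varphi$.
\end{proposition}

\begin{proof}
Let $a\in L^2(M)^N$ and $\eps>0$. We apply Proposition~\ref{prop:conc} to the $2N$-tuple $(a,\overline{La})$. Deleting components does not increase the cost. With Lemma~\ref{lem:cost}(2), we get
\[
\dd(a,J_{r_n}\Lambda a)\le\eps,\qquad\dd\big(J_{r_n}\overline{\Lambda\overline{La}},La\big)=\dd\big(\overline{La},J_{r_n}\Lambda\overline{La}\big)\le\eps .
\]
On the span of the functions $\mathbf 1_{\Omega_k}a_j$, the maps $f\mapsto\Lambda_kf$ and $f\mapsto\overline{\Lambda_k\overline{Lf}}$ are two linear isometries into $L^2(\R^d)$. So there is a unitary operator $U=\bigoplus U_k$ such that $U\Lambda a=\overline{\Lambda\overline{La}}$. Hence
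\[
\dd(a,La)\le2\eps+\dd(J_{r_n}\Lambda a,J_{r_n}U\Lambda a).
\]
The tuple $\Lambda a$ and the operator $U$ do not depend on $n$. The last term thus tends to zero, by Theorem~\ref{thm:local}.
\end{proof}

\subsection{Connecting the basins}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $\mathfrak U$ be the strongly closed group of unitary operators $L$ such that $L$ and $L^{-1}$ are STAR. For an open set $O$, let $\mathfrak U(O)$ be the group of all unitary operators equal to the identity on $L^2(M\setminus O)$. We call $O$ \emph{free} if $\mathfrak U(O)\subset\mathfrak U$. By Proposition~\ref{prop:blocks}, $\Omega_1$ is free.

\step{Step 1: Every point has a free neighbourhood.} Let $\varphi\in C_c^\infty(M,\R)$, let $|h|$ be small, and let $\Psi=\Phi_h^\varphi$. All phases are STAR, so $\Psi_*$ is STAR by Lemma~\ref{lem:WKB}. It commutes with complex conjugation, so $\dd(\Psi_*a,a)=\dd(\overline a,\Psi_*\overline a)=0$. Thus $\Psi_*\in\mathfrak U$. By conjugation, $\Psi$ and $\Psi^{-1}$ send free sets to free sets.

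The gradients $\nabla\varphi(x)$ span the tangent space at every point $x$. So the group generated by these diffeomorphisms has open orbits. It acts transitively because $M$ is connected, and the claim follows.

\step{Step 2: If two free sets $O$ and $O'$ meet, their union is free.} Let $L\in\mathfrak U(O\cup O')$, and let $E\subset L^2(O\cup O')$ be a finite-dimensional space. As $L^2(O\cap O')$ has infinite dimension, some $L_1\in\mathfrak U(O)$ maps $\mathbf 1_O(E+LE)$ into $L^2(O\cap O')$. Then $L_1(E+LE)\subset L^2(O')$, so some $L_2\in\mathfrak U(O')$ satisfies $L_2L_1=L_1L$ on $E$. The operator $L_1^{-1}L_2L_1\in\mathfrak U$ coincides with $L$ on $E+L^2(M\setminus(O\cup O'))$. Since $E$ is arbitrary, $L\in\mathfrak U$.

\step{Step 3: Conclusion.} Every compact subset of $M$ lies in a connected compact set, hence in a free set by Steps 1 and 2. If $M$ is closed, $M$ is therefore free. If $M=\R^d$, all balls are free, and the union of the groups $\mathfrak U(B(0,n))$ is strongly dense in the unitary group.
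\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:kick}, with $\U=\R_+$, gives \eqref{hyp:kick}. So every unitary operator is STAR. The rest of the proof uses only this fact.

Two tuples with the same Gram matrix are related by a unitary operator. Lemma~\ref{lem:cost}(3) then gives one implication of Statement 2. Conversely, assume that $b$ is approximately reachable from $a$ in arbitrarily small time. The flow preserves the norm and commutes with constant phases. By \eqref{eq:lip}, we get $\|b_j\|=\|a_j\|$ and $\|b_j-e^{i\theta}b_l\|\le\|a_j-e^{i\theta}a_l\|$ for all $\theta$. Hence $\RE\big(e^{i\theta}(\langle b_j,b_l\rangle-\langle a_j,a_l\rangle)\big)\ge0$ for all $\theta$, and the Gram matrices are equal.

For Statement 1, let $\psi_*=\psi(T;0,\psi_0)\in\Sph$. There are arbitrarily small times $T'$ and controls $u'$ with $\|\psi(T';u',\psi_*)-\psi_1\|<\eps/2$. We use the zero control on $[0,T-T']$, followed by $u'$. The final error is at most $\eps/2+e^{2|\lambda|T'}\|\psi(T-T';0,\psi_0)-\psi_*\|$, which is less than $\eps$ for $T'$ small.
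\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Admissible potentials}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
\emph{Step 1: Openness and density.} In both spaces, the critical points stay in a fixed compact set under small perturbations, and the Morse functions form an open and dense set. Near a Morse function, the minima and their Hessians vary continuously, so (A2) is an open condition. Under (A2), the eigenvectors and the coefficients of $\Gamma$ vary continuously too. Condition (A3) persists when the set of nonzero coefficients grows, so it is open.

Given a Morse function, we add near each local minimum a cut-off polynomial in normal coordinates, with terms of degrees $2$ and $3$. If its coefficients are small, the critical points and their indices do not change. The quadratic terms can be chosen to give (A2), and then the cubic terms to make all the coefficients of $\Gamma$ nonzero.

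\step{Step 2: The function \eqref{ex:torus}.} At a critical point, $j\sin x_j=-\frac3{2d}\sin^2\sigma\cos\sigma$ for all $j$. Hence
\[
|\sin\sigma|\le\sum_j|\sin x_j|\le\tfrac32\sin^2\sigma\,|\cos\sigma|\le\tfrac34|\sin\sigma| ,
\]
so $\sin\sigma=0$ and $x\in\{0,\pi\}^d$. At these points the Hessian is $\mathrm{diag}(j\cos x_j)$. The only local minimum is $0$, where $\mu_j=j$ and $\Gamma=\sigma^3/(2d)$.

\step{Step 3: The function \eqref{ex:Rd}.} Write $W=-e^{-w}$. Since $|(\sin^3)''|\le3$, we have $\nabla^2w\ge(2-\frac32)I$. So $0$ is the only critical point, and (A1) holds. Moreover $W=-1+w+O(|x|^4)$, which gives $\mu_j=2j$ and $\Gamma=\sigma^3/(2d)$.
\end{proof}

\subsection{The potentials \texorpdfstring{\eqref{BCP:torus} and \eqref{BCP:Rd}}{of Beauchard, Carles and Pozzoli}}

We now prove Theorem~\ref{thm:BCP}. By Theorem~\ref{thm:criterion} and the proof of Theorem~\ref{thm:main}, it suffices to find an admissible $W$ satisfying \eqref{hyp:kick}. Let $\mathcal W$ be the vector space of $\varphi\in C^\infty(M,\R)$ such that $e^{it\varphi}$ is STAR for all $t\in\R$. It contains the $W_j$, by Lemma~\ref{lem:kick}. The next lemma is the limit of \cite{DN}, written for tuples.

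\begin{lemma}\label{lem:DN}
If $\varphi\in\mathcal W$, then $e^{-it|\nabla\varphi|^2}$ is STAR for every $t\ge0$.
\end{lemma}

\begin{proof}
For $a\in C_c^\infty(M)^N$, let $\xi(t)=e^{i\varphi/\sqrt\tau}e^{-it|\nabla\varphi|^2/(2\tau)}a$ on $[0,\tau]$. Both $\|(i\partial_t+\frac12\Delta)\xi\|$ and $\|\xi\|_{H^1}$ are $O(\tau^{-1/2})$. By \eqref{eq:approx}, $\dd(\xi(0),\xi(\tau))\to0$. As $e^{\pm i\varphi/\sqrt\tau}$ are STAR, so is $e^{-i|\nabla\varphi|^2/2}$. It remains to replace $\varphi$ by $\sqrt{2t}\,\varphi$.
\end{proof}

\paragraph{On $\T^d$.} For $\eta>0$, Lemma~\ref{lem:DN} shows that \eqref{hyp:kick} holds for
\[
W=W_1+\frac\eta d|\nabla W_2|^2=-\sum_{j=1}^{d-1}j\cos x_j+f(\sigma),\qquad f(\sigma)=-\cos\sigma+\eta(1-\sin2\sigma).
\]
For $\eta$ small, $f$ is a Morse function with a single local minimum $\sigma_0$. There $\sin\sigma_0=2\eta\cos2\sigma_0$, which implies $f'''(\sigma_0)=3\sin\sigma_0\neq0$. Since $(x_1,\dots,x_{d-1},\sigma)$ are coordinates on $\T^d$, $W$ is a Morse function with a single local minimum. With $\mathbf e=(1,\dots,1)$, its Hessian and cubic form at this point are
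\[
\mathrm{diag}(1,\dots,d-1,0)+f''(\sigma_0)\,\mathbf e\mathbf e^T\qquad\text{and}\qquad\tfrac16f'''(\sigma_0)(\mathbf e\cdot x)^3 .
\]
An eigenvector of the Hessian orthogonal to $\mathbf e$ would be an eigenvector of the diagonal matrix. It would then lie on a coordinate axis, which is impossible. Hence the eigenvalues are simple, and no coefficient of the cubic form vanishes in the eigenbasis. So $W$ is admissible.

\paragraph{On $\R^d$.} We saturate as in \cite{DP,BCP}. Lemma~\ref{lem:DN} with $\varphi=x_1$ shows that all constant phases are STAR. For $\varphi\in\mathcal W$ and $t\in\R$, the STAR operators $e^{in^2}e^{-i|\nabla(nx_j+t\varphi/n)|^2}$ converge strongly to $e^{-2it\partial_j\varphi}$ as $n\to\infty$. So $\mathcal W$ is stable under derivatives. It contains $e^{-|x|^2/2}$, hence the Hermite functions. By density and dominated convergence, $e^{i\varphi}$ is STAR for every $\varphi\in L^2(\R^d,\R)$. In particular, the admissible function \eqref{ex:Rd} satisfies \eqref{hyp:kick}. This completes the proof of Theorem~\ref{thm:BCP}.\qed

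\section{Negative results}\label{sec:negative}

\begin{proof}[Proof of Theorem~\ref{thm:negative}]
\emph{Statement 1.} In the coordinates $(x_1,\dots,x_{d-1},\sigma)$, the function $W$ is a sum of shifted cosines. It is therefore invariant under an isometry $\mathcal T(x)=2x^*-x$ of $\T^d$. Let $\psi_0\in\Sph$ be constant. For any control, $\psi\circ\mathcal T$ solves \eqref{eq:single} with $V\circ\mathcal T$ in place of $V$, and has the same initial value as $\psi$. By \eqref{eq:stab},
\[
\|\psi(T)-\psi(T)\circ\mathcal T\|\le2Te^{2|\lambda|T}\|V\|_{L^\infty}.
\]
Thus no $\psi_1\in\Sph$ with $\psi_1\circ\mathcal T=-\psi_1$ is approximately reachable in small time, even up to a global phase.

\step{Statement 2.} Suppose first that $\Gamma$ is invariant under a nontrivial change of signs $\mathcal T$. Let $W=Q+\chi(x/\eta)\Gamma$, with $\chi$ a radial cut-off function. For $\eta$ small, $W$ is uniformly convex, so it has the required properties. It is invariant under $\mathcal T$. By uniqueness, the flow preserves the $\mathcal T$-invariant states, which form a proper closed subset of $\Sph$.

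Suppose now that $\Gamma=\Gamma'(x')+\Gamma''(x'')$. Let $W=Q+\chi(x'/\eta)\Gamma'+\chi(x''/\eta)\Gamma''$, with radial cut-off functions in each group of variables. Again $W$ is uniformly convex for $\eta$ small. It is the sum of a function of $x'$ and a function of $x''$. Since
\[
\log|\psi'\psi''|^2=\log|\psi'|^2+\log|\psi''|^2,
\]
the product of two solutions in the separate variables is a solution; this is the tensorization property of \cite{BM}. By uniqueness and density, the flow preserves the states $\psi'(x')\psi''(x'')$. They also form a proper closed subset of $\Sph$.
\end{proof}

\appendix
\section{Appendix}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
\emph{Statement 1.} The first inequality is obtained with $n=1$, $T_1=0$ and $a^1=a$. The second one is obtained by concatenating two sequences. Consequently
\[
\dd(a,L'La)\le\dd(a,La)+\dd(La,L'La),\qquad\dd(a,La)\le\dd(a,L_na)+\|L_na-La\|,
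\]
which gives the claims on STAR operators.

\step{Statement 2.} If $\psi$ solves \eqref{eq:multi} on $[0,T]$ with the control $u$, then $\overline{\psi(T-t)}$ solves it with the control $u(T-t)$, which takes the same values. This holds for data in $\Sigma$ by uniqueness, and in $L^2$ by density. Reversing and conjugating a sequence from $a$ to $b$ thus gives a sequence from $\overline b$ to $\overline a$, with the same durations and jumps of the same sizes.

\step{Statement 3.} Take a sequence of cost less than $\eps$ and concatenate its controls. The total time is less than $\eps$. By \eqref{eq:lip}, each jump contributes to the final error at most $e^{2|\lambda|\eps}$ times its size.
\end{proof}

\end{document}
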